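\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Almost critical GWP without decay]{Global well-posedness for the one-dimensional, defocusing, mass-supercritical NLS at almost critical regularity and without decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $i\partial_tu+\partial_x^2u=|u|^{2k}u$, $k\ge3$, is globally well-posed on $\R$ for large data whose regularity exceeds the scaling exponent $s_c=\frac12-\frac1k$ only by the factor $\exp(C\sqrt{\log N})$ at frequency $N$. No decay at infinity is required. The admissible data include functions that lie in no $H^s_{\rm loc}$ with $s>s_c$, all functions of uniformly locally finite energy, and all bounded H\"older functions of exponent greater than $1-\frac1k$. The proof uses energies localized to intervals whose length grows with the frequency, together with bilinear Morawetz estimates that do not involve the total mass.
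\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an integer $k\ge3$. We consider the Cauchy problem
\begin{equation}\label{NLS}
\begin{cases} i\partial_tu+\partial_x^2u=F(u):=|u|^{2k}u,\\ u(0,x)=u_0(x),\qquad x\in\R.\end{cases}
\end{equation}
The case $k=3$ is the septic equation. The symmetry
\begin{equation}\label{scaling}
u(t,x)\mapsto \lambda^{-1/k}u(t/\lambda^2,x/\lambda)
\end{equation}
preserves the $\dot H^{s_c}$ norm, where $s_c=\frac12-\frac1k$. The problem is locally well-posed in $H^s$ for $s\ge s_c$ \cite{Caz} and ill-posed for $0<s<s_c$ \cite{CCT}. Conservation of
\[
\text{mass }\int|u|^2\,dx\qquad\text{and}\qquad\text{energy }\int|\partial_xu|^2+\tfrac1{k+1}|u|^{2k+2}\,dx
\]
gives global solutions in $H^1$. This argument fails for rough data and for data that do not decay.

For rough data, global well-posedness and scattering are conjectured down to $\dot H^{s_c}$. The standard tools are Bourgain's high-low method \cite{Bou} and the $I$-method \cite{CKSTT}. With the latter, Colliander, Holmer, Visan and Zhang \cite{CHVZ} proved global well-posedness and scattering for $k=3$ and $s>8/13$. Lee and Yu were the first to go below $s=1/2$.

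\begin{proposition}[\cite{LY}]\label{LYthm}
For $k=3$, the problem \eqref{NLS} is globally well-posed in $H^s(\R)$ when $s>39/89$.
\end{proposition}

In higher dimensions the whole range $s>s_c$ has been reached for algebraic nonlinearities: see Dodson \cite{Dod} for radial data, Su and Zhao \cite{SZ} for the cubic equation on $\R^3$, and \cite{Planar} for $\R^2$.

Global existence for bounded data without decay was raised by Dodson, Soffer and Spencer \cite{DSS}. For the cubic equation, which is completely integrable, it was recently proved in modulation spaces \cite{KWXZ,Kla}. For higher powers, the results in the literature that we know of assume extra structure, such as limit periodicity \cite{Oh} or an $H^1$ perturbation of a smooth periodic function \cite{KK}.

We treat both difficulties together. A wave of frequency $N$ travels a distance of order $N$ in unit time, so we measure it on intervals of that length. Let $Q_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections. For a weight $m(N)\ge1$ put
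\[
\|f\|_{L^p_R}=\sup_{|I|=R}\|f\|_{L^p(I)},\qquad
\|f\|_{X_m}=\sup_{N\ge1}N^{s_c}m(N)\|Q_Nf\|_{L^2_N},
\]
where $I$ ranges over intervals. We write $X^s$ for $X_m$ when $m(N)=N^{s-s_c}$. Then
\begin{equation}\label{embed}
H^s(\R)+H^{s+1/2}_{\rm ul}(\R)+C_b^{s+1/2}(\R)\subset X^s,
\end{equation}
where ``ul'' means uniformly local. The solution space $Y_m(J)\subset L^\infty(J;X_m)$ is defined in Section \ref{secLWP}.

\begin{theorem}[Main Theorem]\label{main}
There is a constant $C_*=C_*(k)$ with the following property. Let
\[
\omega(N)=\exp\big(C_*\sqrt{\log N}\big),
\]
and let $m=\omega$, or $m(N)=N^{s-s_c}$ with $s>s_c$. For every $u_0\in X_m$, the problem \eqref{NLS} has a unique global solution that belongs to $Y_m(J)$ for every compact interval $J$. The map $u_0\mapsto u\in Y_m(J)$ is Lipschitz on bounded subsets of $X_m$. If in addition $u_0\in H^\sigma(\R)$ with $\sigma>0$, then $u\in C(\R;H^\sigma)$.

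For $u_0\in X^s$ and every $\theta>0$, with $C$ depending on $k,s,\theta$ and $\|u_0\|_{X^s}$,
\begin{align}
\|u(t)\|_{X^s}&\le C(1+|t|)^{\frac{1-s_c}{2(s-s_c)}+\theta}&&\text{if }s_c<s<\tfrac12,\label{growth1}\\
\|u(t)\|_{L^\infty}&\le C(1+|t|)^{\frac12+\theta}&&\text{if }s>\tfrac12.\label{growth2}
\end{align}
\end{theorem}

\begin{remark}
The space $X_\omega$ is larger than the union of all $X^s$ with $s>s_c$. For $k=3$ it contains
\[
\cos x+\cos(\sqrt2x)+\psi(x)|x|^{-1/3}\exp\big(-C_*\sqrt{\log(1/|x|)}\big),
\]
where $\psi$ is a bump function supported near the origin. This function does not decay, and it lies in no $H^s_{\rm loc}$ with $s>1/6$. By \cite{CCT}, the exponent $s_c$ cannot be lowered even for data in $H^s(\R)$.
\end{remark}

\begin{remark}
By \eqref{embed}, the theorem applies to $H^\alpha_{\rm ul}$ and $C^\alpha_b$ for all $\alpha>1-\frac1k$. This includes the uniformly local energy space $H^1_{\rm ul}$ and all bounded Lipschitz functions. If $u_0\in C_b^\alpha$ is almost periodic, with arbitrary frequencies, then comparing $u$ with its translates shows that $u(t)$ is almost periodic in $L^2_{\rm ul}$.
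\end{remark}

\begin{remark}
We do not prove the conjecture in $\dot H^{s_c}$. The factor $\omega$ is needed in our argument, and we make no claim about scattering.
\end{remark}

The proof has three main difficulties.
\begin{enumerate}
\item The usual almost conservation law gains a fixed power of $N$ on each of many short time intervals, which cannot suffice near $s_c$. We instead bound the energy increment by bilinear quantities on the whole interval. These satisfy a recursion in frequency. It shows that a scale-invariant size $\e$ persists for $\exp(c\log^2(1/\e))$ units of time, and this is the origin of $\omega$.
\item The energy does not control the integral of the low-frequency potential $|u|^{2k}$ along the path of a fast wave. We therefore use no Strichartz estimates over long times. Terms that cannot be estimated directly are moved into the densities and fluxes of local conservation laws (Proposition \ref{null}).
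\item Every global conserved quantity may be infinite. We control the energy below frequency $N$ on intervals of length proportional to $NT$, for all large $N$ simultaneously.
\end{enumerate}
Several ideas come from earlier work. Pairing a high-frequency density with the low-frequency \emph{energy} in an interaction functional, and closing by induction on frequency, is the strategy of Su and Zhao \cite{SZ}. It builds on Dodson's long-time estimates \cite{Dod}. The bilinear identity \eqref{PV} is due to Planchon and Vega \cite{PV}. Corrected density--flux identities and translation-uniform bilinear bounds follow Ifrim and Tataru \cite{IT}. Local energies on large intervals go back to the theory of infinite particle systems \cite{DF}.

Section \ref{secPre} contains notation and two bilinear tools, and Section \ref{secLWP} the local theory. Section \ref{secEn} bounds the energy increment by a bilinear action, which is estimated in Section \ref{secMor}. Theorem \ref{main} is proved in Section \ref{secMain}.

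\section{Preliminaries}\label{secPre}

Frequencies $K,L,M,N$ are dyadic. Fix an even, real $\varphi\in C_c^\infty([-2,2])$ equal to $1$ on $[-1,1]$. With $D=-i\partial_x$, set
\[
P_{\le N}=\varphi(D/N),\qquad P_N=P_{\le N}-P_{\le N/2},\qquad u_{\le N}=P_{\le N}u,\qquad u_N=P_Nu.
\]
Then $Q_1=P_{\le1}$ and $Q_N=P_N$ for $N>1$. For functions on $J\times\R$ we write
\[
\|f\|_{p,R}=\sup_{|I|=R}\|f\|_{L^p(J\times I)}.
\]
This norm and the $L^p_R$ norm are translation invariant, so convolution in $x$ with an $L^1$ kernel is bounded in both. Summing a Schwartz kernel over intervals gives Bernstein's inequality
\[
\|f\|_{L^q_R}\lesssim N^{\frac1p-\frac1q}\|f\|_{L^p_R}\qquad(p\le q,\ NR\gtrsim1)
\]
for $f$ with frequencies $|\xi|\lesssim N$. In particular $\bigcap_sX^s=C_b^\infty$. A solution is called \emph{smooth} if it lies in $C(J;C_b^\infty)$.

An \emph{average} of a family of functions is its integral against a complex measure of total variation $O(1)$ that does not depend on $(t,x)$. We write $f\preceq g$ if $|f|$ is bounded by an average of spatial translates of $g\ge0$. When $g$ is a product, its factors may be translated independently. By Fourier inversion, a multilinear multiplier with symbol in $C_c^\infty$ is an average of products of translates of its arguments (compare \cite[Proposition 4.2]{LY}).

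A \emph{cutoff adapted to $I$} is a smooth function $0\le\chi\le1$ that equals $1$ on $I$, is supported in $3I$, and satisfies $|\chi^{(n)}|\lesssim_n|I|^{-n}$.

\subsection{Bilinear Estimates}
For a function $z$, define
\[
\rho=|z|^2,\qquad j=2\im(\bar z\,\partial_xz),\qquad \tau=4|\partial_xz|^2-\partial_x^2|z|^2 .
\]
If $i\partial_tz+\partial_x^2z=H$, then direct computation gives
\begin{equation}\label{laws}
\partial_t\rho+\partial_xj=2\im(\bar zH),\qquad
\partial_tj+\partial_x\tau=2\im(\overline{Dz}\,H)+2\im(\bar z\,DH).
\end{equation}
For two functions $z_1,z_2$, the relation $2\bar z\,\partial_xz=\partial_x\rho+ij$ gives
\begin{equation}\label{PV}
\rho_1\tau_2+\rho_2\tau_1-2j_1j_2=4|\partial_x(z_1\bar z_2)|^2-\partial_x^2(\rho_1\rho_2).
\end{equation}

We also need a localized form of the one-dimensional div--curl lemma. Put
\[
[a]_R=\|a\|_{L^\infty_tL^1_R},\qquad [a,b]_R=[a]_R+R^{-1}\|b\|_{1,R}+\|\partial_ta+\partial_xb\|_{1,R}.
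\]

\begin{lemma}\label{divcurl}
Let $a,b,c,d$ be smooth on $J\times\R$, let $R'\ge R$, and let $\chi$ be adapted to an interval of length $R$. Then
\[
\Big|\iint\chi\,(bc-ad)\,dx\,dt\Big|\lesssim[a,b]_{R'}[c]_R+[a]_{R'}[c,d]_R .
\]
\end{lemma}

\begin{proof}
Take $\tilde\chi$ adapted to an interval of length $3R'$ containing $\supp\chi$. Set $g_1=\partial_t(\tilde\chi a)+\partial_x(\tilde\chi b)$ and $g_2=\partial_t(\chi c)+\partial_x(\chi d)$. Then
\[
\frac d{dt}\iint_{x>y}(\tilde\chi a)(x)(\chi c)(y)=\int\chi(bc-ad)+\iint_{x>y}\big(g_1(x)(\chi c)(y)+(\tilde\chi a)(x)g_2(y)\big).
\]
Integrate in time, and use $\|g_1\|_{L^1_{t,x}}\lesssim[a,b]_{R'}$ and $\|g_2\|_{L^1_{t,x}}\lesssim[c,d]_R$.
\end{proof}

\section{Local Well-Posedness}\label{secLWP}

On a compact time interval $J$ define
\begin{align*}
\|u\|_{S_N}&=\sup_{|I|=N}\Big(\|u\|_{L^\infty_tL^2_x(I)}+N^{1/2}\|u\|_{L^\infty_x(I)L^2_t}+N^{-1/4}\|u\|_{L^4_x(I)L^\infty_t}\Big),\\
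\|G\|_{\cN_N}&=\inf_{G=G_1+G_2}\ \sup_{|I|=N}\Big(N^{-1/2}\|G_1\|_{L^1_x(I)L^2_t}+\|G_2\|_{L^{6/5}(J\times I)}\Big).
\end{align*}
Let $\tilde S_N$ and $\tilde\cN_N$ be the same norms with the supremum replaced by the $\ell^2$ sum over a partition of $\R$ into intervals of length $N$. Set
\begin{gather*}
\|u\|_{Y_m}=\sup_NN^{s_c}m(N)\|Q_Nu\|_{S_N},\\
\|u\|_Y=\sum_NN^{s_c}\|Q_Nu\|_{S_N},\qquad
\|f\|_Z=\sum_NN^{s_c}\|Q_Nf\|_{L^2_N}.
\end{gather*}
Since $\sum_N1/\omega(N)<\infty$, we have $Y_\omega\subset Y$ and $X_\omega\subset Z$. In the next two lemmas $J=[0,1]$.

\begin{lemma}\label{linear}
If $i\partial_tu+\partial_x^2u=G$, then
\[
\|Q_Nu\|_{S_N}\lesssim\|Q_Nu(0)\|_{L^2_N}+\|Q_NG\|_{\cN_N}.
\]
The same holds with $\tilde S_N$, $L^2(\R)$ and $\tilde\cN_N$.
\end{lemma}

\begin{proof}
First take $I=\R$ in all the norms and $N>1$. For $f$ at frequency $N$, the Strichartz, local smoothing and maximal estimates \cite{KPV91} give
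\[
\|e^{it\partial_x^2}f\|_{L^6_{t,x}}+N^{1/2}\|e^{it\partial_x^2}f\|_{L^\infty_xL^2_t}+N^{-1/4}\|e^{it\partial_x^2}f\|_{L^4_xL^\infty_t}\lesssim\|f\|_{L^2}.
\]
At this frequency the Duhamel operator maps $L^1_xL^2_t$ to $L^\infty_xL^2_t$ with norm $O(N^{-1})$ \cite{KPV93}. The other Duhamel bounds follow from duality and the mixed-norm Christ--Kiselev lemma \cite{MR}. That lemma says that a bounded integral operator $L^{p_1}_xL^{q_1}_t\to L^{p_2}_xL^{q_2}_t$ stays bounded when restricted to $t'<t$, provided $\max(p_1,q_1)<\min(p_2,q_2)$. For $N=1$, Bernstein's inequality bounds the forcing in $L^1_tL^2_x$ and controls $L^\infty_xL^2_t$ by $L^\infty_tL^2_x$, so the same estimate holds.

To localize, write $Q_N=\tilde Q_NQ_N$ with a slightly larger projection $\tilde Q_N$. Split $Q_Nu(0)$ and $Q_NG$ over intervals of length $N$. Intervals within distance $O(N)$ of $I$ are handled by the estimate on $\R$. By non-stationary phase, the kernel of $e^{it\partial_x^2}\tilde Q_N$ is $O(N(N|x|)^{-10})$ for $|t|\le1$ and $|x|\gg N$. Hence an interval at distance $nN$ from $I$ contributes with a factor $O(n^{-10})$. Summing in $n$ proves both versions.
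\end{proof}

\begin{lemma}\label{nonlinear}
For any placement of complex conjugates,
\[
\Big\|Q_N\prod_{i=1}^{2k+1}u^{(i)}\Big\|_{\cN_N}\lesssim\sum_i\sum_{M\gtrsim N}\|Q_Mu^{(i)}\|_{S_M}\prod_{l\ne i}\|u^{(l)}\|_Y .
\]
The same holds with $\tilde\cN_N$ and $\tilde S_M$.
\end{lemma}

\begin{proof}
Decompose each factor dyadically. Let $g=Q_Mu^{(i)}$ be the factor of largest frequency, so that $M\gtrsim N$. Normalize $\|u^{(l)}\|_Y=1$ for $l\neq i$, and put $W=\sum_{l\ne i}\sum_{L\le M}|Q_Lu^{(l)}|$.

Suppose $f$ has frequencies $|\xi|\lesssim L$ and $\|f\|_{S_L}=L^{-s_c}$. Bernstein gives $\|f\|_{L^\infty}\lesssim L^{1/k}$. Interpolating with $L^4_xL^\infty_t$ gives $\|f\|_{L^{2k}_x(I)L^\infty_t}\lesssim L^{1/2k}$ for $|I|=L$. An interval of length $M$ consists of $M/L$ such intervals. Thus, for $|I|\lesssim M$,
\begin{equation}\label{Wbd}
\|W\|_{L^\infty}\lesssim M^{1/k},\qquad\|W\|_{L^{2k}_x(I)L^\infty_t}\lesssim M^{1/2k},\qquad\|gW^k\|_{L^2(J\times I)}\lesssim\|g\|_{S_M},
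\end{equation}
where the last bound uses the $L^\infty_xL^2_t$ norm of $g$.

If $M\sim N$, then $N^{-1/2}\|gW^{2k}\|_{L^1_x(I)L^2_t}\lesssim\|g\|_{S_M}$.

If $M\gg N$, there is a second factor $g'$ of frequency comparable to $M$, and $|g'|\le W$. By \eqref{Wbd},
\[
\|g'W^{k-1}\|_{L^3}^3\le\|g'W^k\|_{L^2}^2\|W\|_{L^\infty}^{k-2}\lesssim M^{-2s_c}M^{(k-2)/k}=1.
\]
Therefore $\|gg'W^{2k-1}\|_{L^{6/5}}\le\|gW^k\|_{L^2}\|g'W^{k-1}\|_{L^3}\lesssim\|g\|_{S_M}$.

In both cases the bound involves only the restriction of $g$ to $I$, so we may also sum in $\ell^2$ over intervals.
\end{proof}

The same H\"older estimates show that $Y\subset L^{2k+1}_{\rm loc}$, so $F(u)$ is defined for $u\in Y$.

\begin{proposition}\label{LWP}
Let $m$ be as in Theorem \ref{main}, and let $u_0\in X_m$ with $\|u_0\|_{X_\omega}\le D_0$. There is a solution on an interval $[0,t_0]$, with $t_0=t_0(D_0,m)$, and $\|u\|_{Y_m}\lesssim_{D_0,m}\|u_0\|_{X_m}$. It is unique in $Y_\omega$. For such data the solution map is Lipschitz from $Z$ to $Y$, and from bounded subsets of $X_m$ to $Y_m$. If $u_0\in H^\sigma$ with $\sigma>0$, then $u\in C([0,t_0];H^\sigma)$, after reducing $t_0$ in terms of $\sigma$.
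\end{proposition}

\begin{proof}
Suppose first that $\|u_0\|_Z$ is small. Since $s_c>0$, Lemmas \ref{linear} and \ref{nonlinear} show that the Duhamel map is a contraction on a small ball of $Y([0,1])$, with Lipschitz dependence on $u_0\in Z$.

The weight $m$ is nondecreasing and $m(2N)\lesssim m(N)$. The two lemmas therefore bound the Duhamel term in $Y_m$ by $\|u\|_Y^{2k}\|u\|_{Y_m}$. They bound the difference of two Duhamel terms by
\[
(\|u\|_Y+\|u'\|_Y)^{2k}\|u-u'\|_{Y_m}+(\|u\|_{Y_m}+\|u'\|_{Y_m})(\|u\|_Y+\|u'\|_Y)^{2k-1}\|u-u'\|_Y.
\]
Applying this to the Picard iterates gives the claims about $Y_m$. In the same way, Schur's test bounds the iterates in the norm $(\sum_NN^{2\sigma}\|Q_Nu\|_{\tilde S_N}^2)^{1/2}$. This gives $u\in C_tH^\sigma$.

In general, let $u_0^\lambda$ be the rescaled data \eqref{scaling}, with $\lambda$ large and dyadic. Then
\[
\|u_0^\lambda\|_Z\lesssim D_0\lambda^{-1/k}\sum_{N\le\lambda}\frac{N^{1/k}}{\omega(N)}+D_0\sum_{N>\lambda}\frac1{\omega(N)}\longrightarrow0\qquad(\lambda\to\infty).
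\]
For fixed $\lambda$, rescaling changes all our norms by bounded factors. This proves existence with $t_0=\lambda^{-2}$. The same computation shows that any solution in $Y_\omega$ becomes small in $Y([0,1])$ after rescaling, which gives uniqueness.
\end{proof}

In particular, a solution with data in $C_b^\infty$ exists and stays smooth as long as its $X_\omega$ norm stays bounded.

\section{Energy Increment}\label{secEn}

In this section and the next, $\e>0$ is small, $T\ge\e^{-2}$ and $\Gamma\ge1$. The function $u$ is a smooth solution on $J=[0,T']$, where $T'\le T$. Implicit constants do not depend on $\e,T,\Gamma$ or $u$. Define
\begin{equation}\label{defE}
e_N=|\partial_xu_{\le N}|^2+\tfrac1{k+1}|u_{\le N}|^{2k+2},\qquad R_N=\Gamma NT,\qquad\E_N(t)=N^{2s_c-2}\|e_N(t)\|_{L^1_{R_N}}.
\end{equation}
We assume throughout that
\begin{equation}\label{boot}
\E_N(t)\le8\e^2\qquad\text{for all }N\ge1,\ t\in J.
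\end{equation}
For $N<1$ we have $e_N\preceq e_1$. Hence, for all $N$,
\[
\E_N\lesssim\e_N^2,\qquad\text{where }\e_N:=\e\max(1,N^{s_c-1}).
\]
Note that $\e_N\le\e^{1/2}$ when $N\ge\e^{1/2}$.

The bilinear quantities we need, and their expected size, are
\begin{gather*}
A_{M,N}=\sup_{h\in\R}\big\||u_M(\cdot+h)|^2e_N\big\|_{1,R_N},\qquad
B_{M,N}=\sup_{h\in\R}\big\|\partial_x\big(u_M(\cdot+h)\overline{u_N}\big)\big\|_{2,R_N}^2,\\
n_{M,N}=\e_M^2\e_N^2M^{-1-2s_c}N^{2-2s_c}.
\end{gather*}
Let $C_0$ be a large dyadic constant depending only on $k$ and $\varphi$; it is fixed in Section \ref{secMor}. The \emph{action} above frequency $K$ is
\[
\A(K)=1+\sup_{N\ge K}\Big(\sup_{M\ge C_0N}\frac{A_{M,N}}{n_{M,N}}+\sup_{N\le M\le2C_0N}\frac{B_{M,N}}{n_{M,N}}\Big).
\]
It is nonincreasing in $K$, and it is finite because $u$ is smooth.

\begin{theorem}\label{increment}
There are constants $C,C_1$ such that, for $N\ge1$ and $t\in J$,
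\begin{equation}\label{inc1}
\E_N(t)\le3\E_N(0)+C\Gamma^{-1}\e^2+C\e^3\A(1/C_1).
\end{equation}
If $\Gamma$ is large enough, then also
\begin{equation}\label{inc2}
\|u_N(t)\|_{L^2_{R_N}}^2\lesssim\|u_N(0)\|_{L^2_{R_N}}^2+\e^3N^{-2s_c}\A(1/C_1).
\end{equation}
\end{theorem}

We derive this from local conservation laws, which Section \ref{secMor} also needs at frequencies below $1$. So fix $N\ge K\ge\e^{1/2}$, and rescale by \eqref{scaling} so that $N$ becomes $1$. In the new variables $R:=R_1=\Gamma T\ge T\ge1$. We abbreviate
\[
\eta=\e_N,\qquad \A=\A(K/C_1),\qquad\|\cdot\|_p=\|\cdot\|_{p,R}.
\]
All the definitions are scale invariant. Hence, for $L\gtrsim1$, we have $\E_L\lesssim\eta^2$, and the quantities $A_{M,L}$, $B_{M,L}$ are $O(\eta^4M^{-1-2s_c}L^{2-2s_c}\A)$ in their respective ranges of $M$.

A \emph{piece} is a function $q(D)u$ with $q\in C_c^\infty$. It is a \emph{band piece} if $0\notin\supp q$. The letters $U$ and $w$ stand for arbitrary pieces and band pieces. Only finitely many symbols $q$ occur below, and they depend only on $k,\varphi,C_0$. The dyadic constant $C_1$ is taken so large that all the fixed frequencies that occur exceed $1/C_1$.

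\begin{lemma}\label{basic}
The following bounds hold, with all factors translated independently.
\begin{enumerate}
\item[(a)] $\|U\|_\infty\lesssim\eta^{1/(k+1)}$ and $\|w\|_{L^\infty_tL^2_R}+\|w\|_\infty\lesssim\eta$.
\item[(b)] If $L\sim1$ and the symbol of $w$ is supported in $|\xi|\ge4C_0L$, then $\||w|^2e_L\|_1\lesssim\eta^4\A$.
\item[(c)] $\|\partial_x(w\overline{w'})\|_2^2\lesssim\eta^4\A$.
\item[(d)] $\|w|U|^{n}\|_2^2\lesssim\eta^4\A$ for $n\ge k+1$, in particular for $n=2k-1$ and $n=2k$.
\item[(e)] $\||w|^4|U|^{2k}\|_1\lesssim\eta^5\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed large $L$ we have $|U|^{2k+2}+|w|^2\preceq e_L$. Bernstein then gives (a). Part (b) follows from the definition of $A_{M,L}$.

For (c), it suffices to consider $u_M$ and $u_L$ with $M\ge L$ and $M,L\sim1$. If $M\le2C_0L$, use $B_{M,L}$. Otherwise use the product rule, the bound $|u_L|^2+|\partial_xu_L|^2\preceq e_{2L}$, and $A_{M,2L}$.

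Next let $\rho=|w|^2$. On an interval of length $R$,
\[
\sup\rho^3\lesssim R^{-3}\|\rho\|_{L^1}^3+\|\rho\|_{L^1}\|\partial_x\rho\|_{L^2}^2 .
\]
Together with (a), (c) and $T\le R$, this gives $\|w\|_8^8\lesssim\eta^8\A$. By (a) again,
\begin{equation}\label{L10}
\|w\|_{2k+4}^{2k+4}\lesssim\eta^{2k+4}\A .
\end{equation}
For (d), we may take $n=k+1$ by (a). Write $U=q(D)u_{\le L}+w'$ with $L$ small. The first term is handled by (b) and the second by \eqref{L10}. Finally,
\[
|w|^4|U|^{2k}=\big(|w|^2|U|^{2k+2}\big)^{\frac k{k+1}}\big(|w|^{2k+4}\big)^{\frac1{k+1}}.
\]
H\"older's inequality, (d) and \eqref{L10} give (e), because $\frac{6k+4}{k+1}\ge5$.
\end{proof}

The next lemma removes very high frequencies from the nonlinearity.

\begin{lemma}\label{trunc}
Let $L_0\sim1$ and $L=8C_0L_0$. Then $G=P_{\le L_0}\big(F(u)-F(u_{\le L})\big)$ satisfies
\[
\sup_h\big\|e_{L_0}^{1/2}G(\cdot+h)\big\|_1\lesssim\eta^4\A .
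\]
\end{lemma}

\begin{proof}
Write $F(u)-F(u_{\le L})=\sum_{M>L}\big(F(u_{\le M})-F(u_{\le M/2})\big)$. The $M$th term is a sum of monomials with one factor $u_M$. Split each of the other $2k$ factors into $u_{\le cM}$ and a remainder, where $c=c(k)$ is small. A monomial containing no remainder is annihilated by $P_{\le L_0}$.

Every other monomial has the form $u_Mw_MU_M^{2k-1}$, where $w_M$ is a band piece and the $U_M$ are pieces at scale $M$ (that is, with symbols $q(\xi/M)$). Use $A_{M,L_0}$ and Lemma \ref{basic}(d), rescaled to frequency $M$. For any translates,
\[
\|e_{L_0}^{1/2}u_M\|_2\,\|w_MU_M^{2k-1}\|_2\lesssim\eta^2M^{-\frac12-s_c}\A^{\frac12}\cdot\eta^2M^{\frac12}\A^{\frac12}.
\]
This is summable in $M$ because $s_c>0$.
\end{proof}

We call a smooth function $\alpha$ a \emph{corrector} if $\alpha\preceq\sum|w|^2|U|^{2k}$, with a finite sum. We call $\gamma$ a \emph{source} if $\|\gamma\|_1\lesssim\eta^4\A$. By Lemma \ref{basic}(a), every corrector satisfies $[\alpha]_R\lesssim\eta^3$. We write $g\equiv0$ if
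\[
g=\partial_t\alpha+\partial_x\beta+\gamma
\]
with correctors $\alpha,\beta$ and a source $\gamma$.

\begin{proposition}\label{null}
Let $l=u_{\le\delta}$ with $\delta\sim1$. Let $w=a(D)u$ and $y=b(D)u$ be band pieces with real symbols, where $\supp b\subset\{|\xi|\ge8C_0\delta\}$. Then, for every real $q\in C_c^\infty$,
\[
\im\Big(\bar y\,q(D)\big[F(l+w)-F(l)\big]\Big)\equiv0 .
\]
\end{proposition}

\begin{proof}
Put $H=F(l+w)-F(l)$. The bilinear expression $\bar y\,q(D)H-\overline{q(D)y}\,H$ has symbol $q(\xi)-q(\zeta)$, which is divisible by the output frequency $\xi-\zeta$. It is therefore the $x$-derivative of an average of products of translates of $\bar y$ and $H$, and that average is a corrector. Replacing $b$ by $bq$, we may omit $q(D)$.

Now $\bar yH$ is a real linear combination of the monomials
\[
\bar y\,w^{\mu}\bar w^{\nu}\,l^{k+1-\mu}\,\bar l^{\,k-\nu},\qquad\mu+\nu\ge1.
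\]
We first record three types of sources.
\begin{enumerate}
\item[(S1)] A product of $\partial_xl$ or $\partial_x^2l$, a band piece with frequencies $|\xi|\ge4C_0\delta$, and $2k$ further pieces of which at least one is a band piece. This follows from Cauchy--Schwarz and Lemma \ref{basic}(b),(d).
\item[(S2)] A product of $\partial_x(w'\overline{w''})$ and $2k$ pieces of which at least one is a band piece. This follows from Lemma \ref{basic}(c),(d).
\item[(S3)] A product of $2k+2$ pieces, at least two of them band pieces, in which one factor $p(D)u$ has been replaced by $p(D)F(u)$.
\end{enumerate}
To check (S3), write $p(D)F(u)=p(D)F(u_{\le L})+p(D)G$ as in Lemma \ref{trunc}, with $L_0$ large. At least one band piece remains, and it is $\preceq e_{L_0}^{1/2}$. So the term with $G$ is a source. If $0\notin\supp p$, we may subtract $p(D)F(u_{\le c})=0$ for small $c$. Thus in every case the other term is an average of products of $4k+2$ pieces, at least two of them band pieces. Lemma \ref{basic}(d) shows that it is a source.

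\smallskip\noindent\textbf{Case 1: $\mu=\nu+1$.}
The imaginary part of the monomial is $\im(\bar yw)\,\Pi$, where $\Pi=|w|^{2\nu}|l|^{2k-2\nu}$. As a sesquilinear expression in $u$, the function $\im(\bar yw)$ has symbol
\[
\frac1{2i}\big(a(\xi)b(\zeta)-b(\xi)a(\zeta)\big),
\]
which vanishes when $\xi=\zeta$. Hence $\im(\bar yw)=\partial_x\Lambda$, where the symbol of $\Lambda$ is smooth and supported in $(\supp a\times\supp b)\cup(\supp b\times\supp a)$. By a partition of unity, $\Lambda$ is an average of products of two band pieces, one of which has frequencies $|\xi|\ge4C_0\delta$. Now
\[
\im(\bar yw)\Pi=\partial_x(\Lambda\Pi)-\Lambda\,\partial_x\Pi ,
\]
and $\Lambda\Pi$ is a corrector. The last term is of type (S1) when the derivative falls on $|l|^2$, and of type (S2) when it falls on $|w|^2$.

\smallskip\noindent\textbf{Case 2: $\mu\ne\nu+1$.}
Group as many band factors as possible into pairs $w'\overline{w''}$. There remain $n=|\mu-\nu-1|\ge1$ band factors, which are either all conjugated or all unconjugated. After conjugating the monomial if necessary, it equals $\Theta\Pi$. Here $\Theta=w_1\cdots w_n$, and $\Pi$ is a product of pairs and of factors $l,\bar l$.

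Let $\tilde\Theta$ be the $n$-linear multiplier with symbol $(\xi_1^2+\dots+\xi_n^2)^{-1}$ applied to $w_1,\dots,w_n$. The symbol is smooth on their frequency supports, so $\tilde\Theta$ is an average of products of translates of $w_1,\dots,w_n$. Each piece satisfies
\[
\partial_tp(D)u=i\partial_x^2p(D)u-ip(D)F(u).
\]
Hence, modulo terms of type (S3),
\[
\Theta\Pi=i\partial_t(\tilde\Theta\Pi)-i\tilde\Theta\,\dot\Pi ,
\]
where $\dot\Pi$ is the time derivative of $\Pi$ computed with the linear equation. The function $\tilde\Theta\Pi$ is a corrector.

If the derivative in $\dot\Pi$ falls on $l$ or $\bar l$, we get a term of type (S1), since the factor $y$ and one more band factor are still present. If it falls on a pair, that pair becomes
\[
i\partial_x\big(\partial_xw'\,\overline{w''}-w'\,\partial_x\overline{w''}\big).
\]
This gives a term of type (S2), since $\tilde\Theta$ contains a band factor.
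\end{proof}

Let $\rho_N,j_N,\tau_N$ be the densities of Section \ref{secPre} for $z=u_N$, and put
\[
f_N=2\im\Big(\partial_x\overline{u_{\le N}}\,\big(\partial_x^2u_{\le N}-F(u_{\le N})\big)\Big).
\]
For small $\e$ and $N\ge\e^{1/2}$ we have $\|u_{\le N}\|_{L^\infty}^k\le N$. Consequently, with constants depending only on $k$ and $\varphi$,
\begin{equation}\label{speed}
|f_N|+|\partial_xe_N|\preceq Ne_N .
\end{equation}

\begin{proposition}[Local conservation laws]\label{conslaws}
At unit scale,
\[
\partial_t\rho_1+\partial_xj_1\equiv0,\qquad\partial_tj_1+\partial_x\tau_1\equiv0,\qquad\partial_te_1+\partial_x(f_1+f')\equiv0,
\]
where $f'\preceq\eta\,e_1+\sum|w|^2|U|^{2k}$.
\end{proposition}

\begin{proof}
By \eqref{laws}, the first two expressions are sums of terms $\im(\overline{b(D)u}\,q(D)F(u))$, with $b,q$ real and supported in $\frac12\le|\xi|\le2$. By Lemma \ref{trunc}, we may replace $F(u)$ by $F(u_{\le L})$ at the cost of a source. For small $\delta$ we have $q(D)F(u_{\le\delta})=0$. So Proposition \ref{null} applies with $w=u_{\le L}-u_{\le\delta}$.

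For the energy, let $v=u_{\le1}$. With $G$ and $L$ as in Lemma \ref{trunc} for $L_0=1$,
\[
i\partial_tv+\partial_x^2v=F(v)+\cC+G,\qquad\cC=P_{\le1}F(u_{\le L})-F(v).
\]
Differentiating $e_1$ gives
\[
\partial_te_1+\partial_xf_1=2\im\big(\partial_x\bar v\,\partial_x(\cC+G)\big)+2\im\big(\overline{F(v)}\,(\cC+G)\big).
\]
Since $|\partial_xv|+|F(v)|\lesssim e_1^{1/2}$, the terms with $G$ are sources.

Fix a dyadic $c\le1/(4k+2)$. For every dyadic $\delta\le c$,
\begin{equation}\label{comm}
\cC=P_{\le1}\big[F(u_{\le L})-F(u_{\le\delta})\big]-\big[F(v)-F(u_{\le\delta})\big].
\end{equation}
Taking $\delta=c$ shows that $\cC$ and $\partial_x\cC$ are averages of products of $2k+1$ pieces, one of which is a band piece $w$ with frequencies $|\xi|\ge c$. Choose $c'\ll c/(kC_0)$, and put $l=u_{\le c'}$.

Consider first $\partial_x\bar l\,\partial_x\cC$ and $\overline{F(v)}\,\cC$. Split every factor other than $w$ and $\partial_xl$ into $l$ and a band piece. A term containing a second band piece is a source, by Lemma \ref{basic}(b),(d). The remaining terms have the form $w\,\partial_xl\,l^{2k}$ or $w\,l^{4k+1}$, up to conjugates and translations. Their frequencies satisfy $c/2\le|\xi|\lesssim1$, so each is the $x$-derivative of an average of its own translates. We put these averages into $f'$. This is allowed because
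\[
|w||\partial_xl||l|^{2k}+|w||l|^{4k+1}\lesssim|w|^2|l|^{2k}+|\partial_xl|^2|l|^{2k}+|l|^{6k+2}\preceq|w|^2|l|^{2k}+\eta\,e_1 .
\]

It remains to treat the band piece $v-l$. With $y=\partial_x^2(v-l)$,
\[
\im\big(\partial_x\overline{(v-l)}\,\partial_x\cC\big)=\partial_x\im\big(\partial_x\overline{(v-l)}\,\cC\big)-\im(\bar y\,\cC).
\]
The first term on the right is the derivative of a corrector. The symbol of $y$ is real and supported in $|\xi|\ge c'$. Take $\delta=c'/(8C_0)$ in \eqref{comm} and apply Proposition \ref{null} to each bracket. For the second bracket, choose $q=1$ on its frequency support. This gives $\im(\bar y\,\cC)\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{increment}]
Take $K=1$, so that $\eta=\e$, and work at unit scale. Integrate the energy law against a cutoff $\chi$ adapted to an interval of length $R$. The initial term is at most $3\E_1(0)$. The correctors contribute $O(\e^3)$ and the source $O(\e^4\A)$. By \eqref{speed}, the flux contributes $O(TR^{-1}\e^2)=O(\Gamma^{-1}\e^2)$. This proves \eqref{inc1}.

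The mass law is treated in the same way. Its main flux term contributes $O\big(\Gamma^{-1}\sup_t\|u_1(t)\|_{L^2_R}^2\big)$, which is absorbed when $\Gamma$ is large. This proves \eqref{inc2}.
\end{proof}

\section{Almost Morawetz Estimates}\label{secMor}

We return to the original variables and bound the action.

\begin{proposition}\label{recursion}
For suitable $C_0$ there is a constant $C_2$ such that
\[
\A(K)\le C_2\big(1+\e^{1/2}\A(K/C_1)\big)\qquad\text{for all }K\ge\e^{1/2}.
\]
\end{proposition}

\begin{proof}
Write $\A=\A(K/C_1)$ and let $M\ge N\ge K$. Fix $h\in\R$ and an interval $I$ of length $R_N$, and let $\chi$ be adapted to $I$. All quantities at frequency $M$ are translated by $h$.

\smallskip\noindent\textbf{Case 1: $M\ge C_0N$.}
We pair the momentum at frequency $M$ with the energy below frequency $N$. Let $w_M$ and $U_M$ denote band pieces and pieces at scale $M$, and put
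\[
\kappa_M=\sum M^{-2}|w_M|^2|U_M|^{2k}\lesssim\e^{1/2}\sum|w_M|^2 .
\]
Rescaling Proposition \ref{conslaws} gives density--flux pairs $(a,b)$ and $(c,d)$ with
\begin{align*}
a-j_M&\preceq M\kappa_M,&b-\tau_M&\preceq M^2\kappa_M,\\
c-e_N&\preceq N^2\kappa_N,&d-f_N&\preceq N^3\kappa_N+N\e^{1/2}e_N .
\end{align*}
Since $T/R_M\le1/M$ and $T/R_N\le1/N$, they satisfy
\begin{align*}
[a]_{R_M}&\lesssim\e_M^2M^{1-2s_c},&[a,b]_{R_M}&\lesssim\e_M^2M^{1-2s_c}(1+\e_M^2\A),\\
[c]_{R_N}&\lesssim\e_N^2N^{2-2s_c},&[c,d]_{R_N}&\lesssim\e_N^2N^{2-2s_c}(1+\e_N^2\A).
\end{align*}
Lemma \ref{divcurl} therefore yields
\begin{equation}\label{dc}
\Big|\iint\chi(bc-ad)\Big|\lesssim M^2n_{M,N}(1+\e^{1/2}\A).
\end{equation}

The difference between $bc-ad$ and its main part $\tau_Me_N-j_Mf_N$ is
\begin{equation}\label{errs}
\preceq M^2\Big(\kappa_Me_N+N^2\kappa_N\sum|w_M|^2+\e^{1/2}|u_M|^2e_N\Big).
\end{equation}
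We claim that the bracket has $\|\cdot\|_{1,R_N}$ norm $O(\e^{1/2}n_{M,N}\A)$. For its last term this is the definition of $\A$. For the other two, note that $N^2\kappa_N\preceq\e^{1/2}e_{LN}$ for a fixed $L$.

If $M/N$ exceeds a sufficiently large constant, every $w_M$ has frequencies $|\xi|\ge4C_0LN$. The claim then follows again from the definition of $\A$.

Otherwise $M\sim N$. Rescale $N$ to $1$, so that all the $w_M$ are band pieces. The second term is handled by Lemma \ref{basic}(e). In the first term use $e_1\lesssim e_\delta+\sum|w|^2$, with $\delta$ so small that Lemma \ref{basic}(b) applies. The part with $e_\delta$ is handled by (a) and (b), and the rest by (e). This proves the claim.

For the main part, integration by parts gives
\[
\iint\chi(\tau_Me_N-j_Mf_N)=4\iint\chi|\partial_xu_M|^2e_N+\iint\partial_x\rho_M\,\partial_x(\chi e_N)-\iint\chi j_Mf_N .
\]
We have $|\partial_x\rho_M|+|j_M|\preceq M|u_M|^2$ and $|\chi'|\lesssim N$. By \eqref{speed}, the last two integrals are $O(MN\,A_{M,N})$. We also have $M^2|u_M|^2\preceq|\partial_xu_M|^2$. Taking the supremum over $h$ and $I$, we conclude that
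\[
M^2A_{M,N}\le C'MN\,A_{M,N}+O\big(M^2n_{M,N}(1+\e^{1/2}\A)\big),
\]
where $C'$ depends only on $k$ and $\varphi$. We now fix $C_0\ge2C'$. The first term on the right is then absorbed, which gives the desired bound for $A_{M,N}$.

\smallskip\noindent\textbf{Case 2: $N\le M\le2C_0N$.}
Rescale $N$ to $1$. Apply Lemma \ref{divcurl} to the corrected mass law at one frequency and the corrected momentum law at the other, in both orders, and add the results. As in \eqref{dc}, the sum is $O(\eta^4(1+\eta^2\A))$. Every product involving a corrector is $\preceq\sum|w|^4|U|^{2k}$, and so contributes $O(\eta^5\A)$ by Lemma \ref{basic}(e). By \eqref{PV},
\[
4\iint\chi|\partial_x(u_M\overline{u_1})|^2\le\iint|\chi''|\rho_M\rho_1+O\big(\eta^4(1+\eta\A)\big).
\]
The first term on the right is $O(TR^{-2}\eta^4)=O(\eta^4)$. Since $\eta\le\e^{1/2}$, this is the desired bound for $B_{M,N}$.
\end{proof}

\begin{theorem}\label{action}
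There is $c_0>0$ such that, if $\e$ is small and $T\le\exp\big(c_0\log^2(1/\e)\big)$, then $\A(1/C_1)\lesssim1$.
\end{theorem}

\begin{proof}
We first show the crude bound
\begin{equation}\label{crude}
\A(K)\lesssim\A(1)+T\e^{-2}\qquad\text{for }K\le1.
\end{equation}
Let $N<1$. If $M\ge C_0$, then $A_{M,N}\lesssim A_{M,1}$, because $e_N\preceq e_1$, and $n_{M,N}=n_{M,1}$. In all the remaining terms of $\A(K)$ with $N<1$ we have $M\lesssim1$. There \eqref{boot} and Bernstein give $A_{M,N}+B_{M,N}\lesssim T\e^2$, while $n_{M,N}\gtrsim\e^4$. This proves \eqref{crude}.

Let $n$ be the largest integer with $C_1^{-n}\ge\e^{1/2}$, so that $n\sim\log(1/\e)$. Apply Proposition \ref{recursion} with $K=C_1^{-1},\dots,C_1^{-n}$. Using $C_2\e^{1/2}\le\e^{1/4}\le\frac12$ and then \eqref{crude}, we get
\[
\A(1/C_1)\le2C_2+\e^{n/4}\A(C_1^{-n-1})\lesssim1+\e^{n/4}\big(\A(1/C_1)+T\e^{-2}\big).
\]
The term $\e^{n/4}\A(1/C_1)$ is finite and can be absorbed. If $c_0$ is small, then $\e^{n/4}T\e^{-2}\le1$.
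\end{proof}

\section{Proof of Main Theorem}\label{secMain}

We fix $\Gamma$ so large that \eqref{inc2} holds and $C\Gamma^{-1}\le\frac12$ in \eqref{inc1}. The quantities $R_N$ and $\E_N$ are still given by \eqref{defE}. The previous two sections combine to give the following a priori estimate.

\begin{proposition}\label{key}
There is $\e_0>0$ with the following property. Let $u$ be a smooth solution on $[0,T']\subset[0,T]$. Suppose that $0<\e\le\e_0$ and $N$ satisfy
\begin{equation}\label{range}
\e^{-2}\le TN^2\le\exp\big(c_0\log^2(1/\e)\big),
\end{equation}
and that $\E_M(0)\le\e^2$ for all $M\ge N$. Then, for $t\in[0,T']$,
\[
\E_N(t)\le4\e^2,\qquad\|u_N(t)\|^2_{L^2_{R_N}}\lesssim\|u_N(0)\|_{L^2_{R_N}}^2+\e^3N^{-2s_c}.
\]
\end{proposition}

\begin{proof}
By scaling we may take $N=1$. Since $u$ is smooth, $\E_M(t)=O_{u,T}(M^{2s_c-1})\to0$ as $M\to\infty$, uniformly in $t$. Hence $\sup_{M\ge1}\E_M(t)$ is continuous in $t$.

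On any initial time interval where this supremum is at most $8\e^2$, Theorems \ref{increment} and \ref{action} bound it by $3\e^2+\frac12\e^2+O(\e^3)\le4\e^2$. By continuity, this bound holds on all of $[0,T']$. The second estimate now follows from \eqref{inc2}.
\end{proof}

\subsection{Global Well-Posedness}
Set $C_*=4/\sqrt{c_0}$. By time reversal it suffices to work on $[0,T]$ with $T\ge1$. For the a priori estimates, let $m=\omega$, or $m(N)=N^\nu$ with $0<\nu<1/k$. Let $u$ be a smooth solution with $\|u_0\|_{X_m}\le D_0$.

We first bound the initial energies. For $1\le L\le N$, cover an interval of length $R_N$ by intervals of length $L$. With Bernstein's inequality, and since $m\ge1$, this gives
\[
\|\partial_xQ_Lu_0\|_{L^2_{R_N}}\lesssim D_0R_N^{\frac12}\frac{L^{1/k}}{m(L)},\qquad
\|Q_Lu_0\|_{L^{2k+2}_{R_N}}\lesssim D_0R_N^{\frac1{2k+2}}\Big(\frac{L^{1/k}}{m(L)}\Big)^{\frac1{k+1}}.
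\]
For our choices of $m$, the sums over $L\le N$ are dominated by the term $L=N$. Since $2s_c-1+\frac2k=0$, we obtain
\begin{equation}\label{init}
\E_N(0)\le\e(N)^2,\qquad\e(N):=\frac{B\,T^{1/2}}{m(N)},
\end{equation}
for some $B=B(D_0,m)\ge1$. The function $\e(N)$ is nonincreasing.

Take $m=\omega$. For all $N\ge N_0(D_0,T)$ we have
\[
\e(N)\le\e_0,\qquad\log\frac1{\e(N)}\ge\frac{C_*}2\sqrt{\log N},\qquad\e(N)^{-2}\le TN^2\le N^4 .
\]
By the choice of $C_*$, condition \eqref{range} holds with $\e=\e(N)$. Proposition \ref{key} then gives
\begin{equation}\label{final}
\E_N(t)\le4\e(N)^2\qquad\text{for all }N\ge N_0,
\end{equation}
as long as $t\le T$ and the solution exists. We have $N^2|u_N|^2\preceq e_{2N}$, and $N^2|u_N|^2\preceq e_{N_0}$ when $N<N_0$. So \eqref{final} and Bernstein's inequality imply
\begin{equation}\label{pieces}
\begin{gathered}
N^{s_c}m(N)\|u_N(t)\|_{L^2_N}\lesssim BT^{1/2}\quad(N\ge N_0),\\
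\|u_N(t)\|_{L^2_N}\lesssim N^{-1}N_0^{1-s_c}\quad(1<N<N_0),\qquad
\|u_{\le N_0}(t)\|_{L^\infty}\lesssim N_0^{1/k}.
\end{gathered}
\end{equation}
Thus $\|u(t)\|_{X_\omega}\le C(D_0,T)$. By Proposition \ref{LWP}, all smooth solutions are global.

For general $u_0\in X_\omega$, the smooth data $P_{\le N}u_0$ are bounded in $X_\omega$ and converge to $u_0$ in $Z$. Their solutions are uniformly bounded in $X_\omega$ on $[0,T]$, so Proposition \ref{LWP} can be iterated with a uniform time step. The solutions therefore converge in $Y([0,T])$ to a solution with data $u_0$ that obeys the same bounds.

The same iteration proves uniqueness, Lipschitz dependence, and persistence of the $X^s$ and $H^\sigma$ norms for all $s>s_c$ and $\sigma>0$.

\subsection{Polynomial Bounds}
By the approximation above, it suffices to consider smooth solutions. Take $m(N)=N^\nu$ with $0<\nu<1/k$, and let $0<\mu<\nu$. Choose
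\[
N_0\sim C(D_0,\nu,\mu)\,T^{\frac1{2(\nu-\mu)}}
\]
with a large constant. For $N\ge N_0$ we then have $\e(N)\le N^{-\mu}$ and $T\le N$. Hence \eqref{range} holds, and so do \eqref{final} and \eqref{pieces}.

If $s_c<s<\frac12$, take $\nu=s-s_c$. Then \eqref{pieces} gives
\[
\|u(t)\|_{X^s}\lesssim T^{1/2}+N_0^{1-s_c}.
\]
Choosing $\mu$ small proves \eqref{growth1}.

If $s>\frac12$, take $\frac2{3k}<\nu<\frac1k$. The second estimate in Proposition \ref{key} and Bernstein's inequality give
\[
\|u_N(t)\|_{L^\infty}\lesssim T^{1/2}N^{\frac12-s}+N^{1/k}\e(N)^{3/2}\qquad(N\ge N_0).
\]
Both terms decay geometrically in $N$, and $\e(N_0)\le1$. Summing and using \eqref{pieces}, we obtain
\[
\|u(t)\|_{L^\infty}\lesssim T^{1/2}+N_0^{1/k}.
\]
Choosing $\nu$ close to $1/k$ and $\mu$ small proves \eqref{growth2}. This completes the proof of Theorem \ref{main}. \qed

\end{document}
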